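\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hor}{\omega^{\mathrm{hor}}}
\newcommand{\rrm}{r_{\mathrm{Rm}}}

\begin{document}

\centerline{\bf\large THE LIMIT OF THE K\"AHLER-RICCI FLOW}
\smallskip
\centerline{\bf\large ON FANO BUNDLES IS SMOOTH}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the K\"ahler-Ricci flow on a bundle with Fano fiber, in a class for which the fibers collapse in finite time. For every fiber and every initial metric in such a class, we prove that the flow converges to a smooth K\"ahler metric on the base. If the fiber is K\"ahler-Einstein, as it is for projective bundles, the convergence is in $C^\infty$ on the total space and at the optimal rate.
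\end{abstract}

\section{Introduction}

Let $\pi:X\to B$ be a holomorphic fiber bundle, locally trivial in the analytic topology, between compact connected K\"ahler manifolds. Assume that the fiber $F$ is connected, that $\dim X=n$, and that $k=\dim F$ satisfies $0<k<n$. Let $\omega=\omega(t)$ solve the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial}{\partial t}\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0 .
\end{equation}
We absorb the factor $2\pi$ into Chern classes, and suppose that
\begin{equation}\label{class}
[\omega_0]+Tc_1(K_X)=[\pi^*\omega_B]
\end{equation}
for some $T>0$ and some K\"ahler metric $\omega_B$ on $B$. Then $F$ is Fano, and the maximal interval of existence is $[0,T)$ by \cite{TZ}.

For projective bundles over a projective base, Song, Sz\'ekelyhidi and Weinkove \cite{SSW} proved that $(X,\omega(t_i))$ converges in the Gromov-Hausdorff sense, along some sequence $t_i\to T$, to $B$ with a distance uniformly equivalent to that of $\omega_B$. We show that the limit is a smooth K\"ahler metric, whatever the fiber. Write $d_t$ for the distance function of $\omega(t)$, and $\hor(t)$ for the Hermitian metric that $\omega(t)$ induces on the quotient $\pi^*TB$ of $TX$.

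\begin{theorem}\label{thm:main}
There is a smooth K\"ahler metric $\omega_T\in[\omega_B]$ such that $\omega(t)\to\pi^*\omega_T$ as currents as $t\to T$. Moreover, if $d_T$ is the distance function of $\omega_T$, then for all $x,y\in X$ and $\ve>0$,
\[
|d_t(x,y)-d_T(\pi(x),\pi(y))|\le C(T-t)^{1/2},\qquad
|\hor(t)-\omega_T|_{\omega_T}\le C_\ve(T-t)^{1-\ve}.
\]
In particular $(X,\omega(t))$ converges to $(B,\omega_T)$ in the Gromov-Hausdorff sense.
\end{theorem}

Products show that the exponent $1/2$ cannot be improved. The flow can now be continued on $B$ from the smooth initial metric $\omega_T$. For projective bundles, and more generally for K\"ahler-Einstein fibers, we also find the next term.

\begin{theorem}\label{thm:KE}
Suppose that $F$ admits a K\"ahler-Einstein metric. Then there are $\delta>0$ and a smooth closed $(1,1)$-form $\omega_\infty$ on $X$, restricting to a K\"ahler-Einstein metric on every fiber, such that for all $\ell$,
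\[
\big\|\omega(t)-\pi^*\omega_T-(T-t)\omega_\infty\big\|_{C^\ell(X,\omega_0)}\le C_\ell(T-t)^{1+\delta}.
\]
\end{theorem}

Both theorems rest on two estimates (Propositions \ref{prop:key} and \ref{prop:base}), in which $\rho$ denotes the curvature scale of the flow:
\begin{enumerate}
\item[(i)] along any compact K\"ahler-Ricci flow on a finite time interval, a solution $f$ of the heat equation satisfies $|\ddb f|\le C_\ve\rho^{-\ve}$ for every $\ve>0$;
\item[(ii)] in a local trivialization of $\pi$, all derivatives of the K\"ahler potential in the base directions are bounded up to time $T$.
\end{enumerate}
The usual gradient estimate gives only $\rho^{-1}$ in (i). The point of the improvement is that it survives taking products, which allows us to differentiate the equation any number of times without a curvature bound.

To place these results, consider $\mathbb P^2$ blown up at a point, viewed as a bundle over $\mathbb P^1$. Feldman, Ilmanen and Knopf \cite{FIK} conjectured that under \eqref{class} the flow collapses to the base. This was proved for $U(2)$-invariant metrics in \cite{SW}, and along subsequences for all metrics in \cite{SSW}. Fu and Zhang \cite{FZ} extended the latter result to some other Fano bundles. Theorem \ref{thm:KE} says that, without any symmetry, the metrics converge smoothly to a metric on $\mathbb P^1$, and the rescaled fibers converge to round spheres without being moved by automorphisms.

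The closest earlier work is that of Jian and Song, which builds on \cite{JST}. For an arbitrary finite time singularity they proved Type I bounds on the scalar curvature and on the diameters of the fibers, and Gromov-Hausdorff convergence to a unique metric space homeomorphic to the base \cite{JS3,JS4}. For Zariski locally trivial Fano bundles with projective total space and rational initial class, they proved in \cite{JS2} that the limiting potential is $C^{1,1}$, so that the limiting current has bounded coefficients. In that setting they also showed that for K\"ahler-Einstein fibers the curvature is Type I, with product blow-up limits. See \cite{JS1,XZ,CCHZ} for one-dimensional fibers and for surfaces. Thus convergence without subsequences is already known. What is new here is the smoothness of the limit, its identification with the Gromov-Hausdorff limit, the rates, and the expansion in Theorem \ref{thm:KE}. As far as we know, smoothness was open even for ruled surfaces. For collapsing in infinite time, higher order asymptotics were obtained by different methods in \cite{HLT}.

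The proof that $\omega_T$ is smooth uses the work of Perelman \cite{P}, Hein and Naber \cite{HN} and Bamler \cite{B1,B2}. The remaining assertions also use the two Type I bounds of \cite{JS3,JS4}. Estimate (i) can be viewed as a parabolic counterpart of the fact that harmonic functions of subquadratic growth on Ricci-flat K\"ahler cones are pluriharmonic (see \cite{CH}).

We prove (i) in Section \ref{sec:est} and (ii) in Section \ref{sec:smooth}. Theorem \ref{thm:main} is completed in Section \ref{sec:GH}, and Theorem \ref{thm:KE} is proved in Section \ref{sec:KE}.

\section{The main estimates}\label{sec:est}

In this section $\omega(t)$, $t\in[0,T)$, is any solution of \eqref{krf} on a compact K\"ahler manifold $X$, with $T<\infty$. Constants may depend on the solution, but not on points or times. We use the Riemannian metric $g=2\omega(\cdot,J\cdot)$, for which $\partial_tg=-2\Ric$ and $\Delta=\tr_\omega\ddb$. Put $\Box=\partial_t-\Delta$ on functions, and
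\[
\Box\alpha=\partial_t\alpha+\Ric(\alpha)-\Delta\alpha
\]
on $1$-forms. By the Bochner formula this is the heat operator of the Hodge Laplacian. Hence $\Box df=d\Box f$ and, since the metric is K\"ahler, $\Box d^cf=d^c\Box f$. Also $\Box|\alpha|^2=-2|\nabla\alpha|^2+2\langle\alpha,\Box\alpha\rangle$, and $\Box|\alpha|\le|\Box\alpha|$ weakly.

Let $Q(x,t,r)=B_{g(t)}(x,r)\times[\max(0,t-r^2),t]$. Let $\rrm(x,t)$ be the supremum of all $r$ with $|\Rm|\le r^{-2}$ on $Q(x,t,r)$, and set
\[
\rho=\min(\rrm,r_0),\qquad r_0=\sqrt T/2 .
\]
By the distortion estimate for distances, there is $c>0$ such that $\rho\ge r$ on $Q(x,t,r)$ whenever $r\le c\rho(x,t)$. We call a time-dependent tensor $A$ \emph{almost bounded} if
\[
|\nabla^jA|\le C_{j,\ve}\,\rho^{-j-\ve}\qquad\text{for all } j\ge0,\ \ve>0 .
\]
Sums, products and contractions of almost bounded tensors are almost bounded. Our key estimate is the following.

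\begin{proposition}\label{prop:key}
Let $f$ be a smooth function on $X\times[0,T)$ such that $\Box f$ is almost bounded. Then $f$ and $|\nabla f|$ are bounded, and $\ddb f$ is almost bounded.
\end{proposition}

Let $\nu_{x,t_0;t}$ be the conjugate heat kernel measure based at $(x,t_0)$. When the base point is fixed we write, for $0<\sigma\le t_0$,
\[
\nu_\sigma=\nu_{x,t_0;t_0-\sigma}=(4\pi\sigma)^{-n}e^{-q}\,dV_{g(t_0-\sigma)},
\]
and $\|\cdot\|_{p,\sigma}$ for the $L^p(\nu_\sigma)$ norm at time $t_0-\sigma$. These are probability measures, and
\begin{equation}\label{rep}
\frac{d}{d\sigma}\int u\,d\nu_\sigma=-\int\Box u\,d\nu_\sigma .
\end{equation}
We need four known facts. All of them hold uniformly in $(x,t_0)$.

\begin{enumerate}
\item[(a)] The pointed Nash entropies are bounded from below, and $S=\Ric+\nabla^2q-g/(2\sigma)$ satisfies $\int_0^{t_0}\sigma\|S\|_{2,\sigma}^2\,d\sigma\le C$. This is Perelman's entropy formula \cite{P}, together with the lower bound for the $\mu$-entropy of $g(0)$ at scales at most $T$.

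\item[(b)] If $u\ge0$ and $\Box u=0$, then $\|u\|_{2,\sigma}\le\|u\|_{4/3,3\sigma}$. This is the hypercontractivity estimate \cite[Theorem 12.1]{B1}, a consequence of the logarithmic Sobolev inequality of \cite{HN}.

\item[(c)] The Wasserstein distance $W_1^{g(t)}$ between two conjugate heat kernel measures is nondecreasing in $t$. If $D(y,t)=W_1^{g(t)}(\delta_y,\nu_{x,t_0;t})$ and $t=t_0-\sigma$, then the density of $\nu_\sigma$ at $y$ is at most $C\sigma^{-n}\exp(-D(y,t)^2/C\sigma)$. See \cite[Lemma 2.7, Proposition 3.12, Theorem 7.2]{B1}.

\item[(d)] For $2r^2\le t_0$, let $P^*(x,t_0;r)$ be the set of $(y,t)\in X\times[0,T)$ such that $|t-t_0|\le r^2$ and the measures based at $(x,t_0)$ and $(y,t)$ have $W_1$ distance less than $r$ at time $t_0-r^2$. Then
\[
\iint_{P^*(x,t_0;r)}\rrm^{-3}\,dV\,dt\le Cr^{2n-1}.
\]
This is Bamler's integral curvature bound \cite[Theorem 2.28]{B2}, which holds for every exponent less than $4$, with a constant depending on the Nash entropy. The curvature radius used there is not larger than ours.
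\end{enumerate}

\begin{lemma}\label{lem:int}
For all $(x,t_0)$ and $0<\sigma\le t_0$,
\[
\int_\sigma^{\min(2\sigma,t_0)}\!\int_X\rho^{-3}\,d\nu_{\sigma'}\,d\sigma'\le C\sigma^{-1/2}.
\]
\end{lemma}

\begin{proof}
It suffices to treat $\rrm$ in place of $\rho$. Since $\rrm\ge c$ for $t\le T/2$, we may assume $t_0\ge T/2$.

First we claim that $\int_0^T\int_X\rrm^{-3}\,dV\,dt<\infty$. For $a=T/2$ or $a=3T/4$, the measures $\nu_{y,t;a}$ with $y\in X$ and $a\le t<a+r_0^2$ form a totally bounded set for $W_1^{g(a)}$, because $X$ is compact. By (c), $X\times[T/2,T)$ is therefore covered by finitely many sets $P^*(\cdot,\cdot;r_0)$. The claim follows from (d).

For $j\ge0$ let $E_j$ be the set of $(y,t)$ with $\sigma\le t_0-t\le2\sigma$ and $D(y,t)<j\sqrt\sigma$. Then
\[
\iint_{E_j}\rrm^{-3}\,dV\,dt\le C(j\sqrt\sigma)^{2n-1}.
\]
Indeed, if $2j\sqrt\sigma\le r_0$ then $E_j\subset P^*(x,t_0;2j\sqrt\sigma)$ by (c), and we apply (d). Otherwise we apply the claim. On $E_j\setminus E_{j-1}$ the density of the heat kernel is at most $C\sigma^{-n}e^{-cj^2}$. Now sum over $j$.
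\end{proof}

The next lemma is the source of the gain in Proposition \ref{prop:key}. For a $1$-form $\alpha$ put
\[
[\alpha]_\sigma=\inf_{v\in C^\infty(X)}\|\alpha-dv\|_{2,\sigma}.
\]
This is a seminorm, and the infimum is attained by the weighted Hodge decomposition.

\begin{lemma}\label{lem:curl}
Let $0<\sigma_1\le\sigma_2\le t_0$, and suppose that $\Box\alpha=0$ on $X\times[t_0-\sigma_2,t_0-\sigma_1]$. Then for every $\ve>0$,
\[
[\alpha]_{\sigma_1}\le C_\ve(\sigma_1/\sigma_2)^{\frac12-\ve}\,\|\alpha\|_{2,\sigma_2}.
\]
\end{lemma}

\begin{proof}
We argue by duality. Let $\gamma(\sigma_1)$ be the component of $\alpha$ orthogonal to the exact forms in $L^2(\nu_{\sigma_1})$. Extend it to $\sigma\in[\sigma_1,\sigma_2]$ by solving the linear parabolic system
\[
\partial_\sigma\gamma-\Ric(\gamma)=\Delta\gamma-2\nabla_{\nabla q}\gamma .
\]
By \eqref{rep} and integration by parts,
\begin{equation}\label{dual}
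\frac{d}{d\sigma}\int\langle\beta,\gamma\rangle\,d\nu_\sigma=0\quad\text{if }\Box\beta=0,\qquad\qquad
\frac{d}{d\sigma}\|\gamma\|_{2,\sigma}^2=-2\|\nabla\gamma\|_{2,\sigma}^2 .
\end{equation}

We use the first identity twice. Take $\beta=dv$, where $v$ solves the heat equation with arbitrary data at time $t_0-\sigma$. This shows that $\gamma(\sigma)$ is orthogonal to the exact forms, that is, $\operatorname{div}(e^{-q}\gamma)=0$ for every $\sigma$. Next take $\beta$ with arbitrary data at time $t_0-\sigma$, where $\sigma\ge3\sigma_1$. Since $|\beta|$ is dominated by the solution of the heat equation with the same data, (b) gives
\[
\int\langle\beta,\gamma\rangle\,d\nu_\sigma=\int\langle\beta,\gamma\rangle\,d\nu_{\sigma/3}\le\|\beta\|_{4/3,\sigma}\|\gamma\|_{2,\sigma/3}.
\]
Hence
\begin{equation}\label{L4}
\|\gamma\|_{4,\sigma}\le\|\gamma\|_{2,\sigma/3}.
\end{equation}

Because $\operatorname{div}(e^{-q}\gamma)=0$, integrating by parts and commuting derivatives gives the weighted form of Yano's identity:
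\[
\int(\Ric+\nabla^2q)(\gamma,\gamma)\,d\nu_\sigma=-\int\nabla_i\gamma_j\nabla_j\gamma_i\,d\nu_\sigma\le\|\nabla\gamma\|_{2,\sigma}^2 .
\]
Put $y(\sigma)=\sigma\|\gamma\|_{2,\sigma}^2$. The last inequality, \eqref{dual} and \eqref{L4} imply that for $\sigma\ge3\sigma_1$,
\[
y'(\sigma)\le-2\sigma\int S(\gamma,\gamma)\,d\nu_\sigma\le2\sigma\|S\|_{2,\sigma}\|\gamma\|_{4,\sigma}^2\le6\|S\|_{2,\sigma}\,y(\sigma/3).
\]
For $\sigma\le3\sigma_1$ we have $y(\sigma)\le3y(\sigma_1)$ by \eqref{dual}. Apply Gronwall's inequality to $\max_{[\sigma_1,\sigma]}y$, and then use the Cauchy-Schwarz inequality and (a):
\[
y(\sigma_2)\le3y(\sigma_1)\exp\Big(6\int_{\sigma_1}^{\sigma_2}\|S\|_{2,\sigma}\,d\sigma\Big)\le3y(\sigma_1)\,e^{C\sqrt{\log(\sigma_2/\sigma_1)}}\le C_\ve\Big(\frac{\sigma_2}{\sigma_1}\Big)^{2\ve}y(\sigma_1).
\]
Finally $y(\sigma_1)=\sigma_1[\alpha]_{\sigma_1}^2$, while \eqref{dual} gives
\[
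[\alpha]_{\sigma_1}^2=\int\langle\alpha,\gamma\rangle\,d\nu_{\sigma_2}\le\|\alpha\|_{2,\sigma_2}\big(y(\sigma_2)/\sigma_2\big)^{1/2}.\qedhere
\]
\end{proof}

To pass to pointwise bounds we use the following form of the usual local estimates.

\begin{lemma}\label{lem:local}
Let $t_0\ge T/2$, $r\le\rho(x,t_0)$ and $Q=Q(x,t_0,r)$. For a $1$-form $\beta$ on $Q$,
\begin{equation}\label{loc1}
r^j|\nabla^j\beta|(x,t_0)\le C_j\Big(\sup_Q|\beta|+\sum_{i=0}^jr^{2+i}\sup_Q|\nabla^i\Box\beta|\Big).
\end{equation}
If $\Box\beta=0$ on all of $X\times[t_0-r^2,t_0]$, then
\begin{equation}\label{loc2}
r^j|\nabla^j\beta|(x,t_0)\le C_j\|\beta\|_{2,r^2}.
\end{equation}
\end{lemma}

\begin{proof}
By Shi's estimates, $|\nabla^i\Rm|\le C_ir^{-2-i}$ on $Q(x,t_0,r/2)$. Choose a cutoff $0\le\chi\le1$ supported in this set, with $\chi(x,t_0)=1$ and $|\nabla\chi|^2+|\Box\chi|\le Cr^{-2}$. On its support,
\[
\Box|\nabla^i\beta|^2\le-2|\nabla^{i+1}\beta|^2+C\sum_{l\le i}r^{l-i-2}|\nabla^l\beta||\nabla^i\beta|+2|\nabla^i\beta||\nabla^i\Box\beta| .
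\]
Let $Z=a_0|\beta|^2+\sum_{i=1}^ja_i(\chi r)^{2i}|\nabla^i\beta|^2$, with $a_0\gg\dots\gg a_j=1$. The terms involving derivatives of $\chi$ in the $i$th summand are absorbed by the good terms of the $i$th and $(i-1)$st summands. This leaves
\[
\Box Z\le Cr^{-2}Z+C\sum_{i=0}^jr^{2+2i}|\nabla^i\Box\beta|^2 .
\]
The maximum principle on $Q$ gives \eqref{loc1}. In the second case $\Box Z\le Cr^{-2}Z$ holds on all of $X$, and $Z=a_0|\beta|^2$ at time $t_0-r^2$. So \eqref{loc2} follows from \eqref{rep}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix $0<\ve<1/2$, and put $\alpha=d^cf$ and $A=\Box\alpha=d^c\Box f$. Then $|\nabla^iA|\le C_i\rho^{-1-i-\ve}$. By H\"older's inequality and Lemma \ref{lem:int} on dyadic intervals, for every base point,
\begin{equation}\label{source}
\int_0^\sigma\|\rho^{-1-\ve}\|_{2,\sigma'}\,d\sigma'\le C\sigma^{(1-\ve)/2}.
\end{equation}
Both $|\Box f|$ and $\Box|\alpha|$ are at most $C\rho^{-1-\ve}$. Hence $f$ and $|\nabla f|$ are bounded, by \eqref{rep} and \eqref{source}.

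Now fix $(x,t_0)$ with $t_0\ge T/2$, and let $r=c\rho(x,t_0)$, so that $\rho\ge r$ on $Q(x,t_0,r)$. Duhamel's formula, Lemma \ref{lem:curl} and a dyadic summation using \eqref{source} give
\[
[\alpha]_{r^2}\le Cr^{1-2\ve}\Big(1+\int_{r^2}^{t_0}\sigma^{-\frac12+\ve}\|A\|_{2,\sigma}\,d\sigma\Big)\le Cr^{1-2\ve}.
\]
Let $v$ attain the infimum defining $[\alpha]_{r^2}$, and extend $v$ to $[t_0-r^2,t_0]$ by the heat equation. On this interval write
\[
\alpha=dv+\beta_1+\beta_2,\qquad\text{where }\ \Box\beta_2=A,\quad\beta_2(t_0-r^2)=0 .
\]
Then $\Box\beta_1=0$ and $\|\beta_1\|_{2,r^2}\le Cr^{1-2\ve}$. Applying \eqref{rep} and \eqref{source} at all base points, we see that $|\beta_2|\le Cr^{1-\ve}$ on $X\times[t_0-r^2,t_0]$. We use \eqref{loc2} for $\beta_1$ and \eqref{loc1} for $\beta_2$ to obtain
\[
|\nabla^{j+1}(\beta_1+\beta_2)|(x,t_0)\le C_{j,\ve}\,r^{-j-2\ve}.
\]
Since $dd^cf=d(\beta_1+\beta_2)$ and $\ve$ is arbitrary, the proof is complete.
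\end{proof}

\section{Smoothness of the limit}\label{sec:smooth}

We return to the bundle $\pi:X\to B$, and write $\tau=T-t$. By \eqref{class} there is a volume form $\Omega_X$ with $T\Ric(\Omega_X)=\omega_0-\pi^*\omega_B$. The flow then reads
\[
\omega=\pi^*\omega_B+\tau\Ric(\Omega_X)+\ddb\varphi,\qquad\dot\varphi=\log\frac{\omega^n}{\Omega_X},\qquad\varphi(0)=0 .
\]
We have the standard estimates
\begin{equation}\label{basic}
|\varphi|\le C,\qquad\ddot\varphi=-R\le C,\qquad\omega\ge c\,\pi^*\omega_B .
\end{equation}
The first and third are proved in \cite[Lemma 2.1]{SSW}, by an argument that does not use the type of the fiber.

It follows that $\varphi-Ct$ decreases to a bounded limit, so $\varphi$ converges pointwise to a bounded function $\varphi_T$. On a fiber we have $\ddb\varphi\ge-C\tau\omega_0$. Thus $\varphi_T$ is plurisubharmonic on each fiber, hence constant there, and we regard it as a function on $B$. So $\omega(t)\to\pi^*\omega_T$ as currents, where $\omega_T=\omega_B+\ddb\varphi_T$.

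Fix a coordinate ball $U\subset B$ with coordinates $z$, and a trivialization $\pi^{-1}(U)=U\times F$. We say that an estimate holds \emph{over $U$} if it holds on $\pi^{-1}(K)\times[0,T)$ for each compact $K\subset U$, with constants depending on $K$. The next lemma is due to Fu and Zhang \cite{FZ} in the algebraic setting.

\begin{lemma}\label{lem:horiz}
The vector fields $\partial/\partial z^a$ have bounded $g(t)$-length over $U$.
\end{lemma}

\begin{proof}
The sheaf $\mathcal A=\pi_*TX$ is locally free, since over $U$ it equals $\mathcal O\otimes(\mathbb C^{n-k}\oplus H^0(F,TF))$. Fix a Hermitian metric on it. Evaluation of vector fields is a holomorphic section $\mathrm{ev}$ of $\pi^*\mathcal A^*\otimes TX$. In the Bochner formula for $|\mathrm{ev}|^2$, the curvature of $TX$ cancels the time derivative of $g$. Therefore
\[
\Box|\mathrm{ev}|^2\le C(\tr_\omega\pi^*\omega_B)|\mathrm{ev}|^2\le C|\mathrm{ev}|^2 ,
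\]
and $|\mathrm{ev}|$ is bounded. The $\partial/\partial z^a$ are local sections of $\mathcal A$.
\end{proof}

We now localize Proposition \ref{prop:key}.

\begin{lemma}\label{lem:locU}
Let $f$ be smooth on $\pi^{-1}(U)\times[0,T)$. Suppose that, over $U$, $f$ is bounded and $\Box f$ is almost bounded. Then, over $U$, $|\nabla f|$ is bounded and $\ddb f$ is almost bounded.
\end{lemma}

\begin{proof}
By \eqref{basic}, $\pi$ is uniformly Lipschitz. So for $\pi(x)\in K$ and $r=c_K\rho(x,t)$, the set $Q(x,t,r)$ lies over a fixed compact subset of $U$, and we may use \eqref{loc1} over $U$. Since $\Box dz^a=0$ and $|dz^a|\le C$, the forms $dz^a$ are almost bounded over $U$. Hence, for $\chi\in C_c^\infty(U)$, the tensors $\chi$, $d\chi$ and $\Delta\chi=\tr_\omega\pi^*\ddb\chi$ are both bounded and almost bounded on $X$.

Solve $\Box f_1=\chi\Box f$ on $X$, with $f_1(0)=0$. By Proposition \ref{prop:key}, $f_1$ and $|\nabla f_1|$ are bounded. On the interior of $\{\chi=1\}$, the function $f_2=f-f_1$ is a bounded solution of the heat equation. If $\chi_1$ is a cutoff on the base supported in this interior, then
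\[
\Box\big(\chi_1^2|\nabla f_2|^2+Nf_2^2\big)\le(C-2N)|\nabla f_2|^2\le0
\]
there, for large $N$. By the maximum principle, $|\nabla f|$ is bounded over $U$. Now \eqref{loc1} shows that $df$, and hence $f$, is almost bounded over $U$. Consequently
\[
\Box(\chi f)=\chi\Box f-2\langle\nabla\chi,\nabla f\rangle-f\Delta\chi
\]
is almost bounded on $X$, and we apply Proposition \ref{prop:key} to $\chi f$.
\end{proof}

Let $\Omega$ be the product of the Euclidean volume form on $U$ and a volume form on $F$. Then $\theta=\Ric(\Omega)$ is pulled back from $F$. Write $\omega_B=\ddb p$ on $U$, and set
\[
\Phi=\varphi+p+\tau\log(\Omega/\Omega_X),\qquad\Phi_T=\varphi_T+p .
\]
Then
\begin{equation}\label{localMA}
\omega=\tau\theta+\ddb\Phi,\qquad\dot\Phi=\log\frac{\omega^n}{\Omega}.
\end{equation}
This equation is invariant under translations in $z$, a fact used in \cite[Section 3]{JS2} to bound two derivatives of $\Phi$. Let $D^I$ denote derivatives in the real and imaginary parts of $z$, and put $\eta_I=\ddb D^I\Phi$.

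\begin{proposition}\label{prop:base}
For every multi-index $I$ with $|I|\ge1$, the functions $D^I\Phi$ and $|\nabla D^I\Phi|$ are bounded over $U$, and $\eta_I$ is almost bounded over $U$.
\end{proposition}

\begin{proof}
Differentiating \eqref{localMA} once gives $\Box D\Phi=0$. Differentiating further, we find that for $|I|\ge2$ the function $\Box D^I\Phi$ is a linear combination of the traces
\begin{equation}\label{traces}
\tr\big(\omega^{-1}\eta_{I_1}\cdots\omega^{-1}\eta_{I_l}\big),\qquad l\ge2,\quad|I_i|\ge1,\quad\textstyle\sum_i|I_i|=|I| .
\end{equation}

On each slice $U\times\{w\}$ the function $\Phi$ is locally bounded. So is its complex Hessian, by Lemma \ref{lem:horiz}. These bounds are uniform in $w$ and $t$, so the Euclidean gradient estimate shows that $D\Phi$ is bounded over $U$. The case $|I|=1$ now follows from Lemma \ref{lem:locU}.

Suppose that the proposition is known for orders less than $|I|$. The gradient bound at order $|I|-1$ and Lemma \ref{lem:horiz} show that $D^I\Phi$ is bounded over $U$. In \eqref{traces} each $|I_i|$ is less than $|I|$, so $\Box D^I\Phi$ is almost bounded over $U$. Lemma \ref{lem:locU} completes the induction.
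\end{proof}

Thus the functions $\Phi(\cdot,w,t)$ are bounded in $C^\ell_{\mathrm{loc}}(U)$ for every $\ell$, uniformly in $w$ and $t$. Their limit $\Phi_T$ is therefore smooth. By \eqref{basic}, $\omega_T=\ddb\Phi_T\ge c\,\omega_B$. This proves the first assertion of Theorem \ref{thm:main}.

\section{Gromov-Hausdorff convergence}\label{sec:GH}

From now on we use the estimates of Jian and Song, \cite[Theorem 1.1]{JS3} and \cite[Theorem 1.1]{JS4}, which hold for arbitrary initial K\"ahler metrics. In our setting they state that
\begin{equation}\label{JS}
|R|\le C\tau^{-1},\qquad\operatorname{diam}_{d_t}F_b\le C\tau^{1/2}\quad\text{for every fiber }F_b=\pi^{-1}(b).
\end{equation}
Since $\ddot\varphi=-R$, integration in time gives $|\dot\varphi|\le C(1+|\log\tau|)$ and $|\varphi-\varphi_T|\le C\tau(1+|\log\tau|)$. The function $h=\tau\dot\varphi+\varphi-\varphi_T$ tends to zero as $t\to T$ and satisfies $\dot h=-\tau R$. Hence
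\begin{equation}\label{h}
|h|\le C\tau .
\end{equation}

\begin{lemma}\label{lem:rate}
Over $U$, for all $I$ and $\ve>0$,
\[
|D^I(\Phi-\Phi_T)|\le C_{I,\ve}\,\tau^{1-\ve},\qquad|\hor-\omega_T|\le C_\ve\,\tau^{1-\ve}.
\]
\end{lemma}

\begin{proof}
We have $|\Phi-\Phi_T|\le C\tau(1+|\log\tau|)$. Interpolating on each slice $U\times\{w\}$ with the bounds of Proposition \ref{prop:base} gives the first estimate. In particular the restriction of $\omega$ to a slice is $\omega_T+O(\tau^{1-\ve})$. This restriction differs from $\hor$ by the inner products of the vertical components of the $\partial/\partial z^a$, so it remains to bound these components.

If $\Box u=0$ for $t\ge t'$, then $u^2+2(t-t')|\nabla u|^2$ is a subsolution. By Duhamel's formula, any smooth $u$ on $X\times[0,T)$ therefore satisfies, for $t\ge T/2$,
\[
\sup|\nabla u(t)|\le C\tau^{-1/2}\sup|u(t-\tau)|+C\tau^{1/2}\sup|\Box u| .
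\]
Take $u=\chi D(\Phi-\Phi_T)$ with $\chi\in C_c^\infty(U)$. Here $\Box u$ is bounded, by Proposition \ref{prop:base}, \eqref{basic} and the smoothness of $\Phi_T$. So $|\nabla D(\Phi-\Phi_T)|\le C\tau^{1/2-\ve}$ over $U$. For a vertical unit vector $W$ of type $(1,0)$, \eqref{localMA} now gives
\[
\big|\langle\partial/\partial z^a,W\rangle_\omega\big|=\big|\overline W\,\partial_{z^a}(\Phi-\Phi_T)\big|\le C\tau^{1/2-\ve}.
\]
Hence the vertical components have squared length $O(\tau^{1-2\ve})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the estimate for distances remains. By Lemma \ref{lem:rate}, $\omega\ge(1-C\tau^{1/2})\pi^*\omega_T$. Hence $d_t(x,y)\ge d_T(\pi(x),\pi(y))-C\tau^{1/2}$.

For the reverse inequality, cover $B$ by the interiors of finitely many compact subsets of trivializing balls. Cut a minimizing $\omega_T$-geodesic from $\pi(x)$ to $\pi(y)$ into arcs, each contained in one of these sets. Starting from $x$, lift the arcs one after another to slices of the trivializations. By Lemma \ref{lem:rate}, the resulting path has $g(t)$-length at most $(1+C\tau^{1/2})\,d_T(\pi(x),\pi(y))$. It ends in the fiber containing $y$, and \eqref{JS} gives the required bound.
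\end{proof}

\section{K\"ahler-Einstein fibers}\label{sec:KE}

Let $\kappa_0=\Ric(\kappa_0)$ be a K\"ahler-Einstein metric on $F$. Use the volume form $\kappa_0^k$ in the definition of $\Omega$, so that $\theta=\kappa_0$. All estimates in this section are over $U$, for $t$ close to $T$. Put
\[
s=-\log\tau,\qquad\psi=\tau^{-1}(\Phi-\Phi_T)-ks .
\]
Then
\begin{equation}\label{decomp}
\omega=\pi^*\omega_T+\tau(\kappa_0+\ddb\psi),
\end{equation}
and we must show that $\psi$ converges exponentially fast in $C^\infty$.

Let $\kappa=\kappa(b,s)=\tau^{-1}\omega|_{F_b}$. The determinant of $\omega$ is the product of those of $\tau\kappa$ and $\hor$. So \eqref{localMA} becomes
\begin{equation}\label{fiberflow}
\partial_s\psi=u+\zeta,\qquad u=\psi+\log\frac{\kappa^k}{\kappa_0^k}+a(z),\qquad\zeta=\log\frac{\det\hor}{\det\omega_T},
\end{equation}
where $a$ is a smooth function on $U$, independent of $s$. On each fiber, $\ddb u=\kappa-\Ric(\kappa)$. We also have $\partial_s\psi=h/\tau-k$. Hence \eqref{h} and Lemma \ref{lem:rate} give
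\begin{equation}\label{known}
|\partial_s\psi|+|u|\le C,\qquad|\zeta|\le C_\ve\tau^{1-\ve},\qquad|D^I\psi|\le C_{I,\ve}\tau^{-\ve}.
\end{equation}
Thus each fiber evolves by the normalized K\"ahler-Ricci flow, up to an exponentially small error. Let $m$ be the probability measure proportional to $\kappa^k$, and set
\[
\bar u=\int_Fu\,dm,\qquad Y(b,s)=\int_F(u-\bar u)^2\,dm .
\]

\begin{lemma}\label{lem:C0}
We have $\int^\infty Y(b,s)\,ds\le C$. For each $(b,s)$ there is a K\"ahler-Einstein metric $\kappa_1=\kappa_0+\ddb\psi_1$ on $F$, the pullback of $\kappa_0$ by an automorphism, such that $|\psi(b,\cdot,s)-\psi_1|\le C$.
\end{lemma}

\begin{proof}
Let $\mu$ be the probability measure proportional to $e^{-\psi}\kappa_0^k$, so that $m$ is proportional to $e^u\mu$. The Ding functional $\mathcal D$ has differential $\mu-m$. Since $u$ is bounded,
\[
\frac{d}{ds}\mathcal D(\kappa)=-\int_F(u+\zeta)\,(dm-d\mu)\le-cY+Ce^{-s/2}.
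\]
As $F$ is K\"ahler-Einstein, the properness theorem of \cite{DR} says that
\[
\mathcal D(\kappa)\ge c\inf_{\gamma\in\operatorname{Aut}_0(F)}J(\gamma^*\kappa)-C,
\]
where $J\ge0$ is Aubin's functional with respect to $\kappa_0$. This proves the first assertion, and gives $\gamma$ with $J(\gamma^*\kappa)\le C$.

Write $\gamma^*\kappa=\kappa_0+\ddb v$ with $\sup v=0$. Since $\gamma^*u$ is a bounded Ricci potential of $\gamma^*\kappa$, and $\int e^{-v}\kappa_0^k\ge\int\kappa_0^k$, we have $(\gamma^*\kappa)^k\le Ce^{-v}\kappa_0^k$. The bound on $J$ implies $\int e^{-2v}\kappa_0^k\le C$, by the uniform Skoda estimate on sets of bounded energy (see \cite{BBEGZ}). Ko\l odziej's $L^\infty$ estimate for densities in $L^2$ \cite{K} then gives $|v|\le C$. Take $\kappa_1=(\gamma^{-1})^*\kappa_0$.
\end{proof}

The next lemma recovers the Type I curvature bound of \cite{JS2}, without the algebraic hypotheses made there.

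\begin{lemma}\label{lem:typeI}
Fix $(b,t_0)$, let $\tau_0=T-t_0$, and let $\kappa_1$ be given by Lemma \ref{lem:C0} at this point and time. Put $\omega_1=\pi^*\omega_T+\tau_0\kappa_1$. Then along $F_b$ the metric $\tau_0^{-1}\omega(t_0)$ is uniformly equivalent to $\tau_0^{-1}\omega_1$, and all its covariant derivatives with respect to $\tau_0^{-1}\omega_1$ are uniformly bounded.
\end{lemma}

\begin{proof}
We work in the region $|z-z(b)|\le\sqrt{\tau_0}$, $t_0-\tau_0\le t\le t_0$. By \eqref{known} and Lemma \ref{lem:C0}, the function $w=(\tau/\tau_0)(\psi-\psi_1)$ is bounded there, and so is $\tau_0\dot w$. By \eqref{decomp}, $\tau_0\ddb w\le\omega-\omega_1$. The metric $\tau_0^{-1}\omega_1$ has uniformly bounded geometry. Using the parabolic Schwarz lemma for the second inequality, we get
\[
\tau_0\Box w\ge\tr_\omega\omega_1-C,\qquad\tau_0\Box\log\tr_\omega\omega_1\le C\tr_\omega\omega_1 .
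\]
Let $\chi=\chi(z,t)$ be a cutoff that vanishes on the parabolic boundary and equals $1$ on the region of half the size. By \eqref{basic} we can arrange $\tau_0(|\nabla\chi|^2+|\Box\chi|)\le C$. For large $N$,
\[
\tau_0\Box\big(\log(\chi^2\tr_\omega\omega_1)-Nw\big)\le-\tr_\omega\omega_1+C\chi^{-2}.
\]
The maximum principle gives $\chi^2\tr_\omega\omega_1\le C$.

On each fiber, $\kappa^k/\kappa_1^k$ is a constant multiple of $e^{u-(\psi-\psi_1)}$, and the two volume forms have the same integral. Together with Lemma \ref{lem:rate}, this gives $\omega^n\le C\omega_1^n$. So $\omega$ and $\omega_1$ are uniformly equivalent where $\chi=1$. The interior estimates of \cite{ShW}, for a K\"ahler-Ricci flow uniformly equivalent to a background metric of bounded geometry, give the derivative bounds.
\end{proof}

In particular $\rho\ge c\sqrt\tau$, and up to automorphisms the metrics $\kappa(b,s)$ lie in a $C^\infty$-compact set of K\"ahler metrics on $F$. The functions $u$ and $\zeta$ are bounded in every $C^\ell(F,\kappa)$. By interpolation with \eqref{known},
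\begin{equation}\label{zeta}
\|\zeta\|_{C^\ell(F,\kappa)}\le C_\ell\,e^{-s/2}.
\end{equation}
The proof of the next lemma follows an argument of Phong and Sturm \cite{PS} for the flow on a single Fano manifold.

\begin{lemma}\label{lem:exp}
There is $\delta>0$ such that $\|\partial_s\psi\|_{C^\ell(F,\kappa)}\le C_\ell e^{-\delta s}$ for all $\ell$.
\end{lemma}

\begin{proof}
Write $\Delta_\kappa=\tr_\kappa\ddb$ on the fiber. We claim that there are $\delta,Y_0>0$ such that
\begin{equation}\label{gap}
Y\le Y_0\quad\Longrightarrow\quad\int_F|\partial u|_\kappa^2\,dm\ge(1+\delta)Y .
\end{equation}
If not, there is a sequence $(\kappa_i,u_i)$ with $0<Y_i\to0$ and $\limsup Y_i^{-1}\int|\partial u_i|^2dm_i\le1$. After applying automorphisms and passing to a subsequence, the $\kappa_i$ converge smoothly to a K\"ahler-Einstein metric. The functions $(u_i-\bar u_i)/\sqrt{Y_i}$ subconverge, weakly in $H^1$ and strongly in $L^2$, to some $v$ with mean zero, norm $1$ and $\int|\partial v|^2dm\le1$. By the Lichnerowicz-Matsushima theorem the first eigenvalue of the limit is at least $1$, so $v$ is an eigenfunction with eigenvalue $1$, and $W=\nabla^{1,0}v$ is holomorphic. The Futaki invariant of $F$ vanishes, so $\int W(u_i)\,dm_i=0$. In the limit we get $\int|\partial v|^2dm=0$, a contradiction.

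By interpolation, we may decrease $Y_0$ so that $Y\le Y_0$ also implies $|\Delta_\kappa u|\le\delta$. From \eqref{fiberflow},
\[
\partial_su=(1+\Delta_\kappa)(u+\zeta),\qquad\partial_sm=\Delta_\kappa(u+\zeta)\,m .
\]
So whenever $Y\le Y_0$, \eqref{zeta} and \eqref{gap} give
\[
\partial_sY\le2Y-2\int|\partial u|^2dm+\int(u-\bar u)^2\Delta_\kappa u\,dm+Ce^{-s/2}\le-\delta Y+Ce^{-s/2}.
\]
Choose $s_0$ with $Ce^{-s_0/2}<\delta Y_0$. By Lemma \ref{lem:C0}, $Y\le Y_0$ at some time in $[s_0,s_0+C/Y_0]$. From then on $Y$ stays at most $Y_0$ and decays exponentially, uniformly in $b$.

After decreasing $\delta$, interpolation gives $\|u-\bar u\|_{C^\ell(F,\kappa)}\le C_\ell e^{-\delta s}$ for all $\ell$, with $\delta\le1/2$. Then $\partial_su=u+O(e^{-\delta s})$. Since $u$ is bounded, this forces $u=O(e^{-\delta s})$. The lemma follows from \eqref{fiberflow} and \eqref{zeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KE}]
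On each fiber $\partial_s\kappa=\ddb\,\partial_s\psi$. By Lemma \ref{lem:exp}, the metrics $\kappa(b,s)$ are therefore uniformly equivalent to $\kappa_0$, and $\psi(b,\cdot,s)$ is bounded in every $C^\ell(F,\kappa_0)$.

For $|I|\ge1$, the complex Hessian of $D^I\psi$ along $F_b$ is $\tau^{-1}\eta_I|_{F_b}$. By Proposition \ref{prop:base}, Lemma \ref{lem:typeI} and the bound $\rho\ge c\sqrt\tau$, its $C^\ell(F,\kappa_0)$ norm is $O(\tau^{-\ve})$ for all $\ell$ and $\ve$. Combining this with \eqref{known} and elliptic estimates on $F$, we see that every derivative of $\psi$ on $U\times F$ is $O(e^{\ve s})$ for every $\ve>0$.

For $s\le s'\le s+1$, Lemma \ref{lem:exp} gives $|\psi(s')-\psi(s)|\le Ce^{-\delta s}$. By interpolation, this difference is $O(e^{-\delta s/2})$ in every $C^\ell$ norm over $U$. Summing, $\psi$ converges at this rate to a smooth function $\psi_\infty$. By \eqref{decomp}, the form $\omega_\infty=\kappa_0+\ddb\psi_\infty$ is the limit of $\tau^{-1}(\omega-\pi^*\omega_T)$. It is therefore globally defined, and the estimate holds with $\delta/2$ in place of $\delta$. Its restriction to each fiber is K\"ahler-Einstein because $u\to0$.
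\end{proof}

\begin{remark}
The smoothness argument is local on the base. Let $\pi:X\to B$ be a surjective holomorphic map with connected fibers onto a projective manifold, satisfying \eqref{class} and possibly having singular fibers. Choose an ample line bundle $L$ such that $\pi_*TX\otimes L$ is globally generated. The computation in Lemma \ref{lem:horiz} bounds the global sections of $TX\otimes\pi^*L$, and so that lemma holds on any ball over which $\pi$ is a product. The rest of Section \ref{sec:smooth} is unchanged over such a ball. Hence the limiting current is a smooth K\"ahler metric wherever $\pi$ is locally trivial. This applies, for example, to any surface collapsing onto a curve, away from the singular fibers.

Local triviality is used in an essential way in \eqref{localMA}, and we prove nothing about families whose fibers vary in complex structure. We also leave open whether the $\ve$ in Theorem \ref{thm:main} can be removed when $F$ is not K\"ahler-Einstein.
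\end{remark}

\begin{thebibliography}{BBEGZ}
\small
\bibitem[B1]{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[B2]{B2} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[CCHZ]{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren and J. Zhang, \emph{Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.
\bibitem[CH]{CH} R. Conlon and H.-J. Hein, \emph{Asymptotically conical Calabi-Yau manifolds, I}, Duke Math. J. 162 (2013).
\bibitem[DR]{DR} T. Darvas and Y. Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. 30 (2017).
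\bibitem[FIK]{FIK} M. Feldman, T. Ilmanen and D. Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}, J. Differential Geom. 65 (2003).
\bibitem[FZ]{FZ} X. Fu and S. Zhang, \emph{The K\"ahler-Ricci flow on Fano bundles}, Math. Z. 286 (2017).
\bibitem[HLT]{HLT} H.-J. Hein, M.-C. Lee and V. Tosatti, \emph{Collapsing immortal K\"ahler-Ricci flows}, Forum Math. Pi 13 (2025).
\bibitem[HN]{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\ve$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem[JS1]{JS1} W. Jian and J. Song, \emph{Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles}, arXiv:2609.02878.
\bibitem[JS2]{JS2} W. Jian and J. Song, \emph{Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles II}, arXiv:2609.20513.
\bibitem[JS3]{JS3} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.
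\bibitem[JS4]{JS4} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941.
\bibitem[JST]{JST} W. Jian, J. Song and G. Tian, \emph{Finite time singularities of the K\"ahler-Ricci flow}, arXiv:2310.07945.
\bibitem[K]{K} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[PS]{PS} D. H. Phong and J. Sturm, \emph{On stability and the convergence of the K\"ahler-Ricci flow}, J. Differential Geom. 72 (2006).
\bibitem[ShW]{ShW} M. Sherman and B. Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. 257 (2012).
\bibitem[SSW]{SSW} J. Song, G. Sz\'ekelyhidi and B. Weinkove, \emph{The K\"ahler-Ricci flow on projective bundles}, Int. Math. Res. Not. (2013).
\bibitem[SW]{SW} J. Song and B. Weinkove, \emph{The K\"ahler-Ricci flow on Hirzebruch surfaces}, J. Reine Angew. Math. 659 (2011).
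\bibitem[TZ]{TZ} G. Tian and Z. Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).
\bibitem[XZ]{XZ} T. Xu and Z. Zhang, \emph{Finite time singularities of collapsing K\"ahler Ricci flow on ruled surfaces}, arXiv:2609.01442.
\end{thebibliography}

\end{document}
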